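\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}

\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}
\title{Exponential Fermi acceleration in a Lorentz process\\ with shrinking holes in walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a finite horizon Sinai billiard with periodically moving scatterers. Once in each period it is cut into chambers by walls whose holes shrink, close and later reopen. Suppose that the relative areas of the chambers at closing differ from those at reopening. We prove that all initial conditions outside a set of finite Lebesgue measure gain energy exponentially, at a rate equal to the relative entropy of the two area distributions. Up to a convergent factor, the energy is a geometric random walk whose steps become independent at high speed. This establishes, for a class of chaotic billiards, the acceleration law predicted by Gelfreich, Rom-Kedar, Shah and Turaev. The dynamics is deterministic and no resonance condition is imposed.
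\end{abstract}

\textbf{
A fast particle in a slowly deforming chaotic container gives back almost all the energy it receives during a cycle. This balance should fail if a hole in a partition closes for part of the cycle. The particle is then trapped on one side, apparently at random, and its energy is multiplied by a factor that depends on the side. We prove that Newton's equations really produce this randomness, cycle after cycle, and that the resulting growth of energy is exponential.
}

\section{Introduction}

N\'andori and Sz\'asz \cite{NSz} placed a wall with a shrinking hole in a periodic Lorentz process and identified the diffusive limit of the position. Their scatterers stand still, so the energy is conserved. When the scatterers move, the basic question about such time-dependent models goes back to Fermi \cite{F}: does a typical particle gain energy, and how fast? We show that walls with shrinking holes make the gain exponential.

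If the frozen table is always ergodic, then the product of energy and area is an adiabatic invariant \cite{A,K}, and the energy is expected to grow only polynomially \cite{LRA,GRT}. Gelfreich, Rom-Kedar, Shah and Turaev \cite{GRST} observed that the invariant is destroyed if the table is periodically split and reunited. Assuming the adiabatic law and the independence of successive cycles, they derived a random walk with positive drift for the logarithm of the energy, and confirmed it numerically; see also \cite{GRT}.

Less has been proved. Individual accelerating orbits were constructed in \cite{GT,GRT}. Zhou \cite{Z} and Karagulyan and Zhou \cite{KZ} found large families of exponentially accelerating orbits in rectangles with moving slits or platforms. There the horizontal speed is conserved and is fixed at a resonant value, so these families are null sets of the four-dimensional phase space. Both papers point to the difficulty of finding a set of positive measure in general. We know of no such result for a chaotic billiard.

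Classical averaging theorems cannot provide one, since they hold outside a set of small relative measure. The flow preserves volume. Hence orbits issued from a bounded set fill, at any given time, only a fraction $O(V^{-2})$ of the region where the speed is of order $V$, and they might all lie in the exceptional set.

We now define the model. Put $\omega(\theta)=(\cos\theta,\sin\theta)$ and let $\perp$ denote rotation by $\pi/2$. The torus $\mathbb R^2/\mathbb Z^2$ contains finitely many pairwise disjoint closed convex scatterers. Each has a $C^\infty$ support function $H(\theta,t)$ of period $1$ in $t$. The boundary point with outer normal $\omega(\theta)$, the radius of curvature and the normal velocity are
\[
q(\theta,t)=H\omega+H_\theta\omega^\perp,\qquad \rho=H+H_{\theta\theta}>0,\qquad w=H_t .
\]
The particle moves freely in the complement $Q(t)$ of the scatterers. At a collision its velocity $v$ becomes $v-2(v\cdot\omega(\theta)-w)\,\omega(\theta)$. We make four assumptions.

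\begin{enumerate}
\item[(H1)] \emph{Finite horizon.} There is $\tau_*$ such that, at all times, every segment of length $\tau_*$ meets the interior of a scatterer.
\item[(H2)] \emph{Walls.} There are $m\ge2$ vertical circles, the walls, at mutual distances greater than $\tau_*$. Each scatterer either never meets a wall, or meets just one and is always symmetric with respect to it. The walls divide $Q(t)$ into chambers $Q_1(t),\dots,Q_m(t)$.
\item[(H3)] \emph{Holes.} The particle is reflected by the solid part of the walls and passes through the rest. The solid part is $1$-periodic in time. For some $0<t_1<t_2<t_3<t_4<1$, it is empty during $[t_4,1+t_1]$ and is the whole of the walls during $[t_2,t_3]$. Between finitely many \emph{switching times} per period, it is a finite union of arcs whose endpoints, the \emph{tips}, are Lipschitz functions of time.
\item[(H4)] \emph{Pauses.} The scatterers are at rest in a neighborhood of the time set $[0,t_2]\cup[t_3,t_4]$.
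\end{enumerate}

Thus the holes may shrink continuously according to any Lipschitz law, or snap shut like trapdoors. Reflections from the walls do not change the speed. The phase space at time $0$ is $Q(0)\times\mathbb R^2$, with Lebesgue measure $\Leb$. Let $E(t)=|v(t)|^2/2$, and let $\sigma_n$ be the index of the chamber occupied during $[n+t_2,n+t_3]$.

Next we describe the limiting process. With $|\cdot|$ denoting area, put
\[
p_i=\frac{|Q_i(t_2)|}{|Q(t_2)|},\qquad \bar p_i=\frac{|Q_i(t_3)|}{|Q(t_3)|},\qquad a_i=\log\frac{p_i}{\bar p_i},\qquad \mathfrak h=\sum_i p_ia_i .
\]
The number $\mathfrak h$ is a relative entropy, so it is positive whenever $p\neq\bar p$. The walk proposed in \cite{GRST} makes independent steps, equal to $a_i$ with probability $p_i$. We write $p^{\mathbb N}$ for the corresponding Bernoulli measure on sequences of indices.

\begin{Remark}
Here is an example. Take the square lattice of spacing $1/n$, with $n$ large and even. Put discs of radius $0.4/n$ at its vertices and discs of radius $0.2/n$ at the centers of its cells, and put walls at $x=0$ and $x=1/2$. Let one small disc swell slightly while the walls are complete and shrink back while they are absent. Then $p\ne\bar p$.
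\end{Remark}

Our main result is the following.

\begin{Theorem}\label{main}
Assume (H1)--(H4) and $p\neq\bar p$. There is a set $\mathcal N$ of finite Lebesgue measure, invariant under the period map, with the following properties.
\begin{enumerate}
\item For every initial condition outside $\mathcal N$,
\[
\lim_{t\to\infty}\frac{\log E(t)}{t}=\mathfrak h>0 ,
\]
and $E(n)\exp\big(-\sum_{k<n}a_{\sigma_k}\big)$ converges to a finite positive limit.
\item Under any absolutely continuous initial distribution carried by the complement of $\mathcal N$, the law of $(\sigma_k)_{k\ge0}$ is absolutely continuous with respect to $p^{\mathbb N}$. The processes $n^{-1/2}(\log E(nt)-\mathfrak h nt)$, $0\le t\le1$, converge weakly to Brownian motion with variance $\sum_i p_ia_i^2-\mathfrak h^2$.
\item Let $(q,v)$ have an absolutely continuous law, and start the particle from $(q,Rv)$. As $R\to\infty$, the law of the infinite sequence $(\sigma_k)_{k\ge0}$ converges to $p^{\mathbb N}$ in total variation, and
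\[
\sup_{n\ge0}\Big|\log\frac{E(n)}{E(0)}-\sum_{k<n}a_{\sigma_k}\Big|\to0\quad\text{in probability.}
\]
\end{enumerate}
\end{Theorem}

The steps $a_i$ arise as follows. While the particle is trapped in chamber $i$, the product $E|Q_i|$ is almost constant. While the walls are absent, so is $E|Q|$. Over a full cycle the energy is therefore multiplied by $p_i/\bar p_i$.

Reversing time, we see that outside a set of finite measure the energy also grows as $t\to-\infty$, at the rate $\sum_i\bar p_i\log(\bar p_i/p_i)$. We do not claim that $\mathcal N$ is a null set. The pauses in (H4) are used in the proof, and we do not treat scatterers that move while a wall is partly open.

The proof uses standard pairs, as Chernov and Dolgopyat \cite{CD} did for a billiard with a heavy moving scatterer. Two further arguments deal with the holes. First, we never need the table with a small hole to mix. The choice of the chamber is controlled by the invariance of Liouville measure and by a finite-time version of the central-stable holonomy used in \cite{BNST}. Second, we need no growth lemma in the presence of tips. Orbits that come polynomially close to a singularity form a set of finite measure, and a return time argument disposes of them.

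Section 2 contains the limit theorems for a single stage of the cycle. Theorem \ref{main} is proved in Section 3.

\section{Limit theorems for a fast particle}

The letters $C,c$ denote positive constants that depend only on the model. The speed $V$ is always assumed to be large, and $\varepsilon=1/V$, $L=\log V$.

By (H2), a chamber and its mirror image form a table with smooth convex scatterers on a flat torus. These $m$ doubled chambers and the table $Q(t)$ without walls will be called the \emph{wall-free families}. All of them have finite horizon. A \emph{flight} is the motion between consecutive collisions with scatterers. A fast flight meets the walls at most once, so after unfolding it is a flight in one of the wall-free families. A \emph{corner} is a point where a wall meets the boundary of a scatterer.

Let $d(t)$ be the distance from a freely moving particle to a nearby scatterer. By strict convexity, $|d'|\le V/2$ implies $d''\ge cV^2$. So a fast particle leaving a scatterer in a wall-free family next hits a different one (in the plane). The lengths of flights thus lie in a fixed interval $[\tau_{\min},\tau_{\max}]$, where we take $\tau_{\min}$ smaller than all gaps between scatterers. A collision changes the speed by at most $C$. Hence, at high speed,
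\begin{equation}\label{apriori}
|\log V(t)-\log V(s)|\le C\qquad\text{for } |t-s|\le3 .
\end{equation}
In particular the speed is bounded on bounded time intervals. Reflections preserve $dq\,dv$, and the flux through the boundary is finite for bounded speeds and times. So almost every orbit has finitely many collisions in finite time, none of them singular. The period map $T$ is therefore invertible almost everywhere and preserves $\Leb$.

\subsection{Standard pairs}

A state just after a collision with a given scatterer is written $(\theta,\alpha,t,V)$. The collision takes place at $q(\theta,t)$ and the outgoing velocity is $V\omega(\alpha)$. The relative normal speed, divided by $V$, is
\[
\chi=\cos(\alpha-\theta)-w/V\ge0 .
\]
A \emph{standard curve} $W$ is a $C^2$ curve of states on one scatterer, parametrized by $\alpha$ in an interval of length $|W|\le\delta_0$, such that
\begin{equation}\label{std}
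\begin{gathered}
c_0\le\theta_\alpha\le 2/3,\qquad V|t_\alpha|,\ |V_\alpha|\le C_1,\\
|\theta_{\alpha\alpha}|\le C_2\theta_\alpha,\qquad V|t_{\alpha\alpha}|,\ |V_{\alpha\alpha}|\le C_3 .
\end{gathered}
\end{equation}
A \emph{standard pair} $\ell=(W,f)$ also carries a probability density $f(\alpha)$ such that $\log f$ is $1/3$-H\"older with constant $C_4$. It defines a probability $\PP_\ell$ and an expectation $\EE_\ell$ on orbits. Let $V(\ell)$ and $t(\ell)$ be the speed and time at the midpoint. We say that $\ell$ is \emph{at time} $s$ if $|t(\ell)-s|\le C/V(\ell)$, and that it is \emph{long} if $|W|\ge V(\ell)^{-13}$.

In a wall-free family we iterate a pair as follows. Cut $W$ at the parameters whose flight is tangent to a scatterer or ends with $\chi=k^{-2}$ for an integer $k\ge k_0$. Map the remaining intervals to the next collision. Divide images longer than $\delta_0$ into parts with lengths in $[\delta_0/2,\delta_0]$. We call the resulting curves, with their conditional densities, the \emph{pieces}. Primes will refer to the next collision.

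\begin{Proposition}\label{growth}
The constants can be chosen so that, in every wall-free family and at all large speeds, the pieces are standard pairs. Moreover, there are $\lambda,\vartheta<1$ such that $|d\alpha/d\alpha'|\le\lambda$ and the piece $W'$ containing the next state satisfies
\begin{equation}\label{Z}
\EE_\ell\big(1/|W'|\big)\le\vartheta/|W|+C .
\end{equation}
\end{Proposition}

\begin{proof}
We choose $c_0,C_1,C_2,C_3,k_0,C_4,\delta_0$ in this order, and the threshold for the speed last. Terms $O(\varepsilon)$ may depend on $C_1,C_2,C_3$. If $\tau$ is the length of the flight, then
\begin{gather}
q(\theta',t')=q(\theta,t)+\tau\omega(\alpha),\qquad t'=t+\tau/V,\label{flight}\\
\alpha'=2\theta'+\pi-\alpha+\varepsilon G_1,\qquad V'=V+G_2 .\label{refl}
\end{gather}
Here $G_1,G_2$ are smooth functions of $(\theta',\alpha,t',\varepsilon)$, and $G_2=2w'\cos(\alpha'-\theta')+O(\varepsilon)$.

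We use $\theta'$ as the independent variable, which removes the singularity at tangencies. Eliminating $\tau$ from (\ref{flight}) leaves two equations for $(\alpha,t')$. Up to sign, their Jacobian determinant is $\tau+\rho\cos(\alpha-\theta)\theta_\alpha+O(\varepsilon)\ge\tau_{\min}/2$. Thus $\alpha$ and $t'$ are $C^2$ functions of $\theta'$, with first two derivatives $O(1)$ and $O(\varepsilon)$ respectively. In particular, the remainders in (\ref{J}) and (\ref{alpha}) below have derivatives $O(\varepsilon)$.

Let $x(\alpha,\cdot)$ be the free trajectory with parameter $\alpha$. Put $Z=\partial_\alpha x(\alpha,t')$ and $\tilde\omega=\omega(\alpha)-\varepsilon\,\partial_tq(\theta',t')$. Differentiate the identity $x(\alpha,t')=q(\theta',t')$ and take the scalar product with $\tilde\omega^\perp$. This eliminates $dt'$ and gives the exact formula
\begin{equation}\label{J}
J:=-\frac{d\alpha}{d\theta'}=\frac{\rho'\chi'}{D},\qquad
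D=\frac V{V'}\,Z\cdot\tilde\omega^\perp=\tau+\rho\cos(\alpha-\theta)\theta_\alpha+O(\varepsilon).
\end{equation}
So $0<J\le J_*:=4\max\rho/\tau_{\min}$, and by (\ref{refl})
\begin{equation}\label{alpha}
d\alpha'/d\theta'=2+J+O(\varepsilon).
\end{equation}
The first condition in (\ref{std}) is therefore preserved with $c_0=1/(3+J_*)$, and $|d\alpha/d\alpha'|\le\lambda:=J_*/(1+J_*)$.

In the next three estimates $C$ does not depend on $C_1,C_2,C_3$. Differentiating $t'=t+\tau/V$ and $V'=V+G_2$ gives
\[
V'|t'_{\alpha'}|,\ |V'_{\alpha'}|\le\lambda C_1+C+O(\varepsilon).
\]
Next differentiate the logarithm of (\ref{alpha}) with respect to $\alpha'$. The only term not bounded by $C+O(\varepsilon)$ comes from differentiating $\theta_\alpha$ in $D$. Since $\rho|\cos(\alpha-\theta)|\theta_\alpha\le D$, we get
\[
|\theta'_{\alpha'\alpha'}|/\theta'_{\alpha'}\le\lambda^2C_2+C+O(\varepsilon).
\]
Choose $C_1$ and $C_2$ so that these two bounds reproduce themselves. By (\ref{refl}), $d^2\alpha/d\alpha'^2=2\theta'_{\alpha'\alpha'}+O(\varepsilon)$. A second differentiation of $t'$ and $V'$ now gives
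\[
V'|t'_{\alpha'\alpha'}|,\ |V'_{\alpha'\alpha'}|\le\lambda^2C_3+C(1+C_1)(1+C_2)+O(\varepsilon).
\]
So (\ref{std}) is preserved if $C_3$ is large.

On any standard curve $|\chi_\alpha|\le C$, and $|\chi_\alpha|\ge c$ where $\chi\le1/2$. A piece on which $(k+1)^{-2}<\chi'<k^{-2}$ thus has length at most $Ck^{-3}$. By (\ref{J}), $\log|d\alpha/d\alpha'|$ is the sum of $\log\chi'$ and a function with bounded derivative. Hence it is $1/3$-H\"older on every piece, with a constant $C(k_0)$. The new density is standard as soon as $\lambda^{1/3}C_4+C(k_0)\le C_4$.

It remains to prove (\ref{Z}). Only boundedly many scatterers can be reached from $W$. For one of them, let $g(\alpha)$ be the minimum over time of its signed distance to $x(\alpha,\cdot)$. This function is Lipschitz. Where it is small, the normal at the closest point is perpendicular to $\tilde\omega$, so
\begin{equation}\label{gap}
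|g_\alpha|\ge c
\end{equation}
by (\ref{J}). For small $\delta_0$, the trajectories meeting this scatterer therefore form an initial or a final subinterval of $W$. Consequently those which meet it first form an interval.

Suppose that some flight from $W$ ends with $\chi'\ge2k_0^{-2}$. If $\delta_0$ is small, all trajectories from $W$ meet that scatterer with $\chi'>k_0^{-2}$, and nothing behind it is reached. So this happens for at most one scatterer, which gives a single image interval. On the other scatterers $\chi'$ is small and monotone, and $|d\alpha/d\alpha'|\le C\chi'$. Summing over the image intervals before the final subdivision, we obtain
\[
\sum\sup|d\alpha/d\alpha'|\le\lambda+C\sum_{k\ge k_0}k^{-2},
\]
which is less than $1$ for large $k_0$. As $\sup f\le e^{C_4\delta_0^{1/3}}/|W|$, this yields the first term of (\ref{Z}) for small $\delta_0$. Subdivided images contribute at most $2/\delta_0$.
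\end{proof}

Iterating, we get a Markov chain of standard pairs with curves $W_n$. The corresponding partitions of the initial curve form a filtration $\mathcal F_n$.

We call a flight \emph{$\delta$-regular} if it has the following properties: $\chi\ge\delta$ at both ends; after unfolding, it stays at distance at least $\delta$ from all scatterers except the two that it joins; it stays at distance at least $\delta$ from tips and corners; and at switching times it is at distance at least $\delta$ from the walls. In a wall-free family the last two conditions are dropped.

\begin{Lemma}\label{regular}
\begin{enumerate}
\item[(a)] Perturb a $\delta$-regular flight so that its direction, its position at each time, and the scatterers with their normals change by at most $\eta\le c\delta^2$. The new flight joins the same scatterers and behaves in the same way at the walls. Its length and final state change by at most $C\eta/\delta$.
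\item[(b)] In a wall-free family, the parameters of a standard curve whose flights are not $\delta$-regular have measure at most $C\delta$.
\item[(c)] The initial conditions with $R\le|v|\le2R$ that have a flight which is not $\delta$-regular, within a given bounded time, have Lebesgue measure at most $C\delta R^3$. If the scatterers are at rest, they make up a fraction at most $C\delta R$ of each of these energy shells.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) follows from the implicit function theorem, since the final scatterer is met at an angle at least $c\delta$. Part (b) follows from (\ref{gap}) and the monotonicity of $\chi$ where it is small.

For (c), use (\ref{apriori}) and the invariance of volume. The flux into a moving disc of radius $\delta$ around a tip or corner is $O(\delta R^3)$. So is the flux of collisions with $\chi<\delta$. A near miss crosses the curve at distance $\delta$ from a scatterer at an angle $O(\sqrt\delta)$, and the flux of such crossings is again $O(\delta R^3)$. Each switching time excludes a volume $O(\delta R^2)$. The same computation applies on a single energy shell.
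\end{proof}

\subsection{Equidistribution in frozen tables}

Freeze a wall-free family at time $t$. Let $F_t$ be its collision map and $\mu_t$ its smooth invariant probability measure. A \emph{frozen standard pair} consists of a curve $(\theta(\alpha),\alpha)$ and a density that satisfy the conditions above not involving $t$ or $V$. These are the usual standard pairs of \cite{CM}, up to the values of the constants, which is immaterial after a bounded number of iterations. Proposition \ref{growth} applies to them with $\varepsilon=0$.

We use two known results. The first is the equidistribution theorem of \cite[Chapter 7]{CM}; its uniformity over compact families of tables is contained in \cite[Theorem $2'$]{SYZ}. The second is the main theorem of \cite{BNST}, which rests on \cite{BDL}. It is needed for one table only.

\begin{Proposition}\label{known}
Let $(W,f)$ be a frozen standard pair.
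\begin{enumerate}
\item[(a)] For every Lipschitz function $g$ and $n\ge C(1+|\log|W||)$, uniformly in $t$,
\[
\Big|\int_W g\circ F_t^n\,f\,d\alpha-\mu_t(g)\Big|\le C\|g\|_{\rm Lip}\,e^{-cn}.
\]
\item[(b)] Let $\Phi$ be the unit speed billiard flow on $Q(0)\times S^1$, without walls, and let $\mu$ be its normalized Liouville measure. Let $\varsigma(\alpha)\in[\tau_{\min}/4,\tau_{\min}/2]$ have first two derivatives bounded by a given constant. If $W$ is short enough, then for every Lipschitz $g$ and $S\ge0$,
\[
\Big|\int_W g\big(\Phi^{S+\varsigma(\alpha)}(\theta(\alpha),\alpha)\big)f\,d\alpha-\mu(g)\Big|\le C|W|^{-1}\|g\|_{\rm Lip}\,e^{-cS}.
\]
\end{enumerate}
\end{Proposition}

In (b), the curve $\Phi^{\varsigma(\alpha)}(\theta(\alpha),\alpha)$ has bounded curvature, is uniformly transversal to the flow and stays a fixed distance from the boundary. These are the conditions imposed in \cite{BNST}.

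\subsection{The adiabatic invariant}

We need the adiabatic law for every long standard pair. For Liouville-typical initial data in a related billiard problem, see \cite{W}.

\begin{Proposition}\label{adiabatic}
Consider a wall-free family with area $A(t)$, and put $I(t)=\log(V(t)^2A(t))$. If $\ell$ is a long standard pair at time $s$ with $V(\ell)=V$, and $0<s'-s\le1$, then
\[
\PP_\ell\big(|I(s')-I(s)|>L^{-2}\big)\le CL^{-2}.
\]
\end{Proposition}

\begin{proof}
Let $\Delta_n$ be the increment of $I$ between collisions $n$ and $n+1$, so that $|\Delta_n|\le C/V$. Put $K=\lceil C_5\log L\rceil$ with $C_5$ large. We first show that every standard pair $\tilde\ell$ with speed comparable to $V$ and length at least $L^{-4}$ satisfies
\begin{equation}\label{mean}
|\EE_{\tilde\ell}\,\Delta_K|\le CL^{-4}/V .
\end{equation}
Write $\varphi=\alpha-\theta$. By (\ref{flight}) and (\ref{refl}),
\[
V(\tilde\ell)\Delta_K=4\,(w\cos\varphi)_{K+1}+\tau_K\,\partial_tA/A+O(K/V),
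\]
where $w$ and $A$ are evaluated at the time $t=t(\tilde\ell)$.

Freeze the table at this time. After discarding a probability $O(L^4/V)$, where $\cos\varphi\le0$, the coordinates $(\theta,\alpha)$ of $\tilde\ell$ form a frozen standard pair. Let $\delta=L^{-20}$. By (\ref{Z}) and Lemma \ref{regular}(b), the first $K+1$ frozen flights are $\delta$-regular with probability at least $1-CK\delta L^4$. On this event, repeated use of Lemma \ref{regular}(a) shows that the true and frozen orbits stay within
\[
(C/\delta)^{K+2}K/V\le V^{-1/2}
\]
of each other for these flights. So we may replace the true orbit by the frozen one.

The function $w\cos\varphi$ is Lipschitz. The frozen flight length $\tau$ is not, but by Lemma \ref{regular} its upper and lower Lipschitz envelopes with constant $C\delta^{-3}$ have means that differ by $O(\delta)$. For large $C_5$, Proposition \ref{known}(a) therefore gives
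\[
V(\tilde\ell)\,\EE_{\tilde\ell}\Delta_K=\mu_t(4w\cos\varphi)+\mu_t(\tau)\,\partial_tA/A+O(L^{-4}).
\]
Let $P$ be the total perimeter. The measure $\mu_t$ has density $\cos\varphi/(2P)$ with respect to arc length and $\varphi$. Hence $\mu_t(4w\cos\varphi)=(\pi/P)\oint w=-\pi\,\partial_tA/P$. The mean free path is $\mu_t(\tau)=\pi A/P$. The two terms cancel, which proves (\ref{mean}).

Now start the chain from $\ell$, and let $N\le CV$ be the first step at which the time at the midpoint is at least $s'$. Then
\[
I(s')-I(s)=\sum_{n<N}\Delta_{n+K}+O(K/V).
\]
Put $\bar\Delta_n=\EE(\Delta_{n+K}\mid\mathcal F_n)$. By (\ref{Z}),
\[
\PP_\ell(n<N,\ |W_n|<L^{-4})\le L^{-4}(\vartheta^nV^{13}+C).
\]
Together with (\ref{mean}), and the trivial bound for the first $CL$ steps, this gives $\EE_\ell\sum_{n<N}|\bar\Delta_n|\le CL^{-4}$.

The variables $\tilde\Delta_n=(\Delta_{n+K}-\bar\Delta_n)1_{n<N}$ satisfy $\EE(\tilde\Delta_n\mid\mathcal F_n)=0$. Along a standard curve $|I_\alpha|\le C/V$. So for $n'>n+K$ the oscillation of $\tilde\Delta_n$ on an atom of $\mathcal F_{n'}$ is at most $C\lambda^{n'-n-K}/V$, whence
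\[
|\EE_\ell\tilde\Delta_n\tilde\Delta_{n'}|\le CV^{-2}\lambda^{n'-n-K}.
\]
Therefore $\EE_\ell(\sum_n\tilde\Delta_n)^2\le CK/V$. We conclude that $\EE_\ell|I(s')-I(s)|\le CL^{-4}$, and Markov's inequality completes the proof.
\end{proof}

\subsection{The closing of the holes}

Under Liouville measure the particle is trapped in chamber $i$ with probability exactly $p_i$, however the holes close. The next statement transfers this fact to a standard pair.

\begin{Proposition}\label{door}
If $\ell$ is a long standard pair at time $0$ with $V(\ell)=V$, then
\[
\PP_\ell(\sigma_0=i)=p_i+O(1/V).
\]
\end{Proposition}

\begin{proof}
As $\sum p_i=1$, the lower bound suffices. Put $\delta=V^{-2}$ and $r=V^{-30}$. Subdividing $\ell$, we may assume that its length is in $[r/2,r]$. All its speeds are then within $Cr$ of $V$. We may also keep the scatterers at rest and the walls complete forever after $t_2$, since this does not affect $\sigma_0$. Fix $N=O(V)$ so large that the $N$-th collision after $t_1$ always takes place after $t_2$.

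Let $Y\in Q(0)\times S^1$ be the position and direction of the particle at time $t_1$. Define $G\subset Q(0)\times S^1$ as follows. A point belongs to $G$ if it is at distance at least $\delta$ from the scatterers, and if the particle passing through it at time $t_1$ with speed $V$ has $\sigma_0=i$ and only $\delta$-regular flights, from the current one up to the $N$-th collision. The dynamics with moving tips preserves $\mu$. So Lemma \ref{regular}(c) gives $\mu(G)\ge p_i-C/V$. We shall prove that
\begin{equation}\label{shift}
\PP_\ell(\sigma_0=i)\ge\PP_\ell(Y+u\in G)-C/V\qquad\text{for all }u\in\mathbb R^3,\ |u|\le r .
\end{equation}

This implies the proposition. Indeed, average over $u$ with a smooth bump of radius $r$. The probability on the right becomes $\EE_\ell g(Y)$, where $\|g\|_{\rm Lip}\le C/r$ and $\mu(g)=\mu(G)$. Before $t_1$ there are no walls, and the particle with parameter $\alpha$ covers the distance $V(\alpha)(t_1-t(\alpha))$. By (\ref{std}) this distance can be written as $S+\varsigma(\alpha)$, with $S\ge cV$ and $\varsigma$ as in Proposition \ref{known}(b). Hence $\EE_\ell g(Y)=\mu(G)+O(r^{-2}e^{-cV})$.

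To prove (\ref{shift}), run the chain of Proposition \ref{growth} in the static table without walls. For a piece $W$ of generation $n$, let $U\subset W$ consist of the orbits whose $n$-th collision is the last one before $t_1$. These sets partition the initial curve, and only $n$ between $cV$ and $CV$ occur. By (\ref{Z}), the total probability of the points of the sets $U$ lying within $V^{-20}$ of an end of their piece is at most $CV^{-19}$. We discard these points.

Fix a piece $W$ with $U\ne\emptyset$. Let $y(\alpha)$ be the position and direction at time $t_1$ of the free trajectory with parameter $\alpha\in W$. By (\ref{std}), $y$ has bounded first and second derivatives. Take a remaining point $\alpha_0\in U$ with $y(\alpha_0)+u\in G$. For $0\le\nu\le1$, launch a particle at time $t_1$ from
\[
y(\alpha_\nu)+(1-\nu)u\qquad\text{with speed}\qquad V+\nu\,(V(\alpha_\nu)-V).
\]
We determine $\alpha_\nu$ by requiring that the direction after the $N$-th collision be independent of $\nu$.

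As long as the sequence of scatterers and wall reflections persists, the path depends smoothly on its starting point and does not depend on the speed. Let $b_0$ be the component normal to the velocity of the $\alpha$-derivative of the starting position. Up to $O(r)$ it is the distance from the last collision plus a nonnegative term, so $\delta/2\le b_0\le C$. By (\ref{J}) and (\ref{alpha}) with $\varepsilon=0$, the derivative of the final direction with respect to $\alpha$ has modulus
\begin{equation}\label{Lambda}
\Lambda_\nu=\prod_{k=0}^{N-1}\Big(1+\frac{2D_k}{(\rho\chi)_{k+1}}\Big),\qquad
D_k=b_k+\tau_k,\qquad \frac1{b_{k+1}}=\frac1{D_k}+\frac2{(\rho\chi)_{k+1}} .
\end{equation}
Here $\tau_0$ is the distance to the first collision. Since $\Lambda_\nu\neq0$, our requirement is a smooth differential equation for $\alpha_\nu$.

We claim that its solution exists up to $\nu=1$. Let $\xi$ be the $\nu$-derivative of the position at fixed path length, in the direction normal to the velocity. Let $\beta$ be the $\nu$-derivative of the direction. Apart from a common change of sign at reflections, a free path of length $\tau$ replaces $\xi$ by $\xi+\tau\beta$, a scatterer replaces $\beta$ by $\beta+2\xi/(\rho\chi)$, and a wall changes nothing. The longitudinal displacement is conserved; see \cite[Chapter 3]{CM}.

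Thus $\xi\beta$ never decreases. It vanishes at the end, so $\xi\beta\le0$ throughout, and then neither $|\xi|$ nor $|\beta|$ ever increases. Initially
\[
\xi=b_0\,\partial_\nu\alpha_\nu+O(r),\qquad \beta=\partial_\nu\alpha_\nu+O(r).
\]
The inequality $\xi\beta\le0$ forces $|\partial_\nu\alpha_\nu|\le Cr/\delta$. The speeds also differ by at most $Cr/\delta$, and the elapsed time is bounded. So the flights of all these particles stay within $\eta=Cr/\delta=CV^{-28}$ of those with $\nu=0$, in direction and in position at equal times.

By Lemma \ref{regular}(a), the sequence of scatterers and wall reflections persists. Also $\alpha_\nu$ stays in $W$. This proves the claim. The same lemma, applied to the flight in progress at time $t_1$, shows that $\alpha_1\in U$. The particle with $\nu=1$ is thus an actual orbit from $\ell$, and it has $\sigma_0=i$.

The map $\alpha_0\mapsto\alpha_1$ is injective, because the differential equation can be solved backward. Its derivative has modulus $\Lambda_0/\Lambda_1$. The $\nu$-derivatives of $b_0$, $\tau_k$ and $(\rho\chi)_k$ are $O(\eta/\delta)$. In (\ref{Lambda}), the partial derivatives of $b_{k+1}$ with respect to $D_k$ and $(\rho\chi)_{k+1}$ are at most $1$. Hence $|\partial_\nu D_k|\le CN\eta/\delta$. Since $D_k$ and $(\rho\chi)_k$ are at least $c\delta$,
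\[
|\partial_\nu\log\Lambda_\nu|\le CN^2\eta/\delta^2\le1/V .
\]
Finally, the density on $W$ changes by a factor $1+O(\eta^{1/3})$ between $\alpha_0$ and $\alpha_1$. So our injection of a subset of $U$ into $U$ preserves measure up to a factor $1+O(1/V)$. Summing over the sets $U$ proves (\ref{shift}).
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Orbits that stay on long curves}

We now iterate standard pairs in the actual billiard. In addition to the earlier cuts, we cut wherever the flight meets a tip or a corner, or meets a wall at a switching time. Cut points are discarded. On each remaining interval the collision map is that of a wall-free family, possibly followed by a mirror reflection. So the pieces are again standard pairs, and $|d\alpha/d\alpha'|\le\lambda$. We do not claim (\ref{Z}) for this chain.

Call a flight at speed $V$ \emph{safe} if it is $V^{-6}$-regular and its final value of $\chi$ differs by at least $V^{-6}$ from every $k^{-2}$, $k\ge k_0$.

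\begin{Lemma}\label{safe}
If a state lies on a long curve and its flight is safe, then the next state lies on a long piece.
\end{Lemma}

\begin{proof}
By Lemma \ref{regular}(a), no cut point is within $cV^{-12}$ of the given parameter. If the curve is cut, the interval containing this parameter therefore has length at least $cV^{-12}$, and so has its image. If the curve is not cut, its length is multiplied by at least $1/\lambda$, while the speed changes by a factor $1+O(1/V)$. Subdivision only produces pieces of length at least $\delta_0/2$.
\end{proof}

Fix a large $R_0$. Let $B$ consist of the initial conditions that have $|v|\le R_0$, or have an unsafe flight during the time interval $[-1,2]$. The $\delta$-neighborhood of the set $\{k^{-2}\}$ has length $O(\delta^{2/3})$. As in Lemma \ref{regular}(c), the unsafe part of the shell $R\le|v|\le2R$ thus has measure at most $CR^3(R^{-6})^{2/3}$. Summing over dyadic shells, we get
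\begin{equation}\label{B}
\Leb(B)<\infty,\qquad \Leb(B\cap\{|v|>R\})\le C/R\quad\text{for }R\ge R_0 .
\end{equation}

We also need to express Lebesgue measure through standard pairs. Near time $0$ the scatterers are at rest and there are no walls. In the coordinates of the last collision before time $0$,
\begin{equation}\label{coord}
dq\,dv=V^2\rho\cos(\alpha-\theta)\,d\theta\,d\alpha\,dt\,dV,\qquad -\tau/V<t\le0 .
\end{equation}
Foliate the larger region $-\tau_{\max}/V\le t\le0$ by the segments on which $\theta-\alpha/2$, $t$ and $V$ are constant. Cut them into parts with lengths in $[\delta_0/2,\delta_0]$. This shows that
\begin{equation}\label{dom}
\Leb|_{\{R\le|v|\le2R\}}\le CR^2\int\PP_\ell\,d\pi_R(\ell),
\end{equation}
where $\pi_R$ is a probability measure on long standard pairs at time $0$ with speeds in $[R,2R]$.

\subsection{Comparison with the random walk}

Start from a long pair $\ell_0$ at time $0$. Let $\ell_n$ be the first piece whose time at the midpoint is at least $n$. Let $\mathcal G_n$ be the $\sigma$-algebra of the chain up to this moment, and put
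\[
V_n=V(\ell_n),\qquad X_n=2\log(V_{n+1}/V_n)-a_{\sigma_n}.
\]
The actual speed at time $n$ differs from $V_n$ by at most $C$.

Let $\zeta$ be the first $n$ such that $V_n<R_0/2$, or the orbit is discarded or lies on a piece that is not long at some step after $\ell_n$, up to and including $\ell_{n+1}$. Then $\{\zeta\ge n\}\in\mathcal G_n$, and $\ell_n$ is long on this event. By Lemma \ref{safe}, for an orbit with initial condition $x$,
\begin{equation}\label{kill}
\zeta=n\quad\text{implies}\quad T^nx\in B .
\end{equation}

\begin{Lemma}\label{period}
Let $\eta(V)=C(\log V)^{-2}$ with a suitable $C$. On the event where $\zeta\ge n$ and $V_n\ge R_0/2$,
\begin{gather*}
\PP(\sigma_n=i\mid\mathcal G_n)\le p_i+\eta(V_n),\\
\PP\big(\zeta>n,\ |X_n|>\eta(V_n)\mid\mathcal G_n\big)\le\eta(V_n).
\end{gather*}
\end{Lemma}

\begin{proof}
By periodicity we may take $n=0$. The first inequality follows from Proposition \ref{door}. For the second, choose $t_2<s_1<s_2<t_3$ and $t_4<s_3<1$ so that the scatterers are at rest near $[0,s_1]$ and near $[s_2,s_3]$. The speed is constant on these two intervals.

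Stop the chain when it passes time $s_1$. The piece then lies in one chamber $Q_i$. If it is long, apply Proposition \ref{adiabatic} to the double of $Q_i$ on $[s_1,s_2]$. Stop again at time $s_3$ and, if the piece is long, apply the same proposition to $Q$ on $[s_3,1]$. On $\{\zeta>0\}$, outside an event of probability $O(L^{-2})$, we obtain
\[
\log\frac{E(1)}{E(0)}=\log\frac{|Q_i(s_1)|}{|Q_i(s_2)|}+\log\frac{|Q(s_3)|}{|Q(1)|}+O(L^{-2})=a_i+O(L^{-2}).\qedhere
\]
\end{proof}

Since $\mathfrak h>0$, we have $\sum p_ie^{-\gamma a_i/2}<1$ for some $\gamma>0$. By (\ref{apriori}), $\log(V_{n+1}/V_n)$ is bounded. So Lemma \ref{period} provides $\kappa>0$ such that, if $R_0$ is large enough,
\[
(V_n/V_0)^{-\gamma}\,e^{2\gamma\kappa n}\,1_{\zeta\ge n}
\]
is a supermartingale. Markov's inequality and the maximal inequality give, for every $b>0$,
\begin{gather}
\PP_{\ell_0}(\zeta\ge n,\ V_n\le V_0e^{\kappa n})\le e^{-\gamma\kappa n},\label{LD}\\
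\PP_{\ell_0}(V_n<be^{\kappa n}\text{ for some }n\le\zeta)\le(b/V_0)^\gamma .\label{max}
\end{gather}
Define
\[
\mathcal D_b=\{\zeta=\infty,\ V_n\ge be^{\kappa n}\text{ for all }n\},\qquad \eta_n=\eta\big(\max(R_0/2,be^{\kappa n})\big).
\]
The sequence $\eta_n$ is summable. Successive conditioning in Lemma \ref{period} gives
\[
\PP_{\ell_0}(\mathcal D_b,\ \sigma_0=i_0,\dots,\sigma_{n-1}=i_{n-1})\le\prod_{k<n}(p_{i_k}+\eta_k).
\]
Hence, for every measurable set $\mathcal A$ of sequences,
\begin{equation}\label{bern}
\PP_{\ell_0}\big(\mathcal D_b,\ (\sigma_k)\in\mathcal A\big)\le\exp\Big(C\sum_k\eta_k\Big)\,p^{\mathbb N}(\mathcal A).
\end{equation}
The second inequality of Lemma \ref{period} gives
\begin{equation}\label{err}
\PP_{\ell_0}(\mathcal D_b,\ |X_n|>\eta_n)\le\eta_n .
\end{equation}

\subsection{The exceptional set has finite measure}

Let $\mathcal N$ be the set of points whose forward orbit visits $B$ infinitely often. Let $B_n\subset B$ be the set of points whose first return to $B$ occurs at time $n$.

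The first return map of $B\cap\mathcal N$ is injective and preserves a finite measure, so it is onto modulo a null set. Almost every point of $\mathcal N$ therefore lies on an excursion between two consecutive visits to $B$, and
\begin{equation}\label{kac}
\Leb(\mathcal N)\le\sum_{n\ge1}n\Leb(B_n).
\end{equation}

Fix $0<\kappa'<\min(\kappa/2,\gamma\kappa/4)$ and let $n$ be large. By (\ref{B}) and the invariance of $\Leb$, the points $x\in B_n$ for which $x$ or $T^nx$ has speed greater than $e^{\kappa'n}$ have measure at most $Ce^{-\kappa'n}$.

For the other points of $B_n$, the speed of $Tx$ lies between $R_0$ and $Ce^{\kappa'n}$. The orbit of $Tx$ avoids $B$ for $n-1$ periods and ends with speed at most $e^{\kappa'n}$. By (\ref{kill}), under any of the pairs in (\ref{dom}) such an orbit has $\zeta\ge n-1$ and $V_{n-1}\le V_0e^{\kappa(n-1)}$. Summing (\ref{dom}) over dyadic shells and using (\ref{LD}), we see that these points have measure at most $Ce^{2\kappa'n}e^{-\gamma\kappa n}$.

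So $\Leb(B_n)$ decays exponentially, and (\ref{kac}) shows that $\Leb(\mathcal N)<\infty$.

\subsection{Proof of statements 1 and 2}

Let $\mathcal H$ be the set of points whose forward orbit never visits $B$. Modulo a null set, the complement of $\mathcal N$ is $\bigcup_{n\ge0}T^{-n}\mathcal H$.

Under any of the pairs in (\ref{dom}), the orbits from $\mathcal H$ have $\zeta=\infty$ by (\ref{kill}). By (\ref{max}), almost all of them belong to $\mathcal D_b$ for some rational $b>0$. On $\mathcal D_b$, estimate (\ref{err}) and the Borel--Cantelli lemma show that $\sum|X_n|<\infty$ almost surely. Hence $E(n)\exp(-\sum_{k<n}a_{\sigma_k})$ has a finite positive limit almost everywhere on $\mathcal H$. By (\ref{bern}), every $p^{\mathbb N}$-null set of sequences has a Lebesgue null preimage in $\mathcal H$.

Both properties pass to $T^{-n}\mathcal H$, because $T$ preserves $\Leb$ and all the $p_i$ are positive. This proves the absolute continuity in statement 2. It also shows that, almost everywhere outside $\mathcal N$,
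\[
\log E(t)=\sum_{k<t}a_{\sigma_k}+O(1),
\]
with a bound depending on the orbit. Here (\ref{apriori}) covers non-integer times.

The strong law of large numbers for $p^{\mathbb N}$ now gives statement 1, after we add an invariant null set to $\mathcal N$. Donsker's theorem remains valid under an absolutely continuous change of measure \cite{Bi}. This gives the rest of statement 2.

\subsection{Proof of statement 3}

Use the coordinates $(\theta-\alpha/2,\ \alpha,\ Vt,\ V/R)$ of the last collision before time $0$. In them the initial law does not depend on $R$. Approximate its density in $L^1$ by a step function on small boxes, compactly contained in the domain of (\ref{coord}). It suffices to treat such a law, and we allow the constants below to depend on it. For large $R$ it is a mixture of long standard pairs with $cR\le V_0\le CR$, and its density with respect to $\Leb$ is at most $CR^{-2}$.

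Take $b=R^{1/2}$. By (\ref{max}), with probability $1-O(R^{-\gamma/2})$ we have $V_n\ge be^{\kappa n}$ for all $n\le\zeta$. If this holds and $\zeta=n$ is finite, then by (\ref{kill}) the point $T^nx$ lies in $B$ and has speed at least $be^{\kappa n}-C$. By (\ref{B}) and the invariance of $\Leb$, the total probability of this is at most
\[
CR^{-2}\sum_{n\ge0}b^{-1}e^{-\kappa n}.
\]
So the probability of $\mathcal D_b$ tends to $1$.

For this choice of $b$ we have $\sum\eta_n\le C/\log R$. By (\ref{bern}), every set $\mathcal A$ of sequences has probability at most $p^{\mathbb N}(\mathcal A)+o(1)$, uniformly in $\mathcal A$. This is convergence in total variation. By (\ref{err}), with probability tending to $1$ we have $\sum|X_n|\le C/\log R$. Finally, on $\mathcal D_b$,
\[
\log\frac{E(n)}{E(0)}-\sum_{k<n}a_{\sigma_k}=\sum_{k<n}X_k+O(1/b)
\]
uniformly in $n$. This completes the proof of Theorem \ref{main}. \qed

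\end{document}
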